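\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title{Nodal length of random spherical harmonics:\\
a hidden chi-square law and a phase transition in the lower tail}
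\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the law of the nodal length $\cL_\ell$ of a Gaussian spherical
harmonic of degree $\ell$ up to a polynomially small error. After centering,
and without rescaling, $\cL_\ell$ lies within $Cp^C\ell^{-\delta}$, in every
Wasserstein distance $\cW_p$, of a Gaussian variable minus an explicit
weighted sum of independent centered chi-square variables. Hence every
cumulant of order at least three has an explicit nonzero limit, and the exact
rate in the central limit theorem is $(\log\ell)^{-3/2}$. The proof combines
an exact diagonalization of the fourth chaos with charged power counting for
the higher chaoses.

The approximation controls tail probabilities up to deviations of size
$\ell^c$. We obtain a Cram\'er--Petrov expansion, which answers for the whole
sphere a question left open by Macci, Rossi and Todino. We also prove a large
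deviation principle for $(\cL_\ell-\E\cL_\ell)/\log\ell$ at speed $\log\ell$.
Its rate function is $16x^2$ for $x\ge-\sqrt2/(3\pi)$ and is affine below
that point.
\end{abstract}

\section{Introduction}

Random spherical harmonics are the Gaussian eigenfunctions of the Laplacian
on the unit sphere. They are the basic compact model of Berry's random waves,
and the length $\cL_\ell$ of their zero set is among the most studied
statistics of the subject; see the survey \cite{WigmanSurvey}. Its mean is
$\pi\sqrt{2\ell(\ell+1)}$. In agreement with a prediction of Berry
\cite{Berry}, Wigman \cite{Wigman} proved that
\begin{equation}
 V:=\Var\cL_\ell=\frac1{32}\log\ell+O(1).
 \label{eq:variance}
\end{equation}
Marinucci, Rossi and Wigman \cite{MRW} then proved a central limit theorem.
Since the variance grows so slowly, terms of order one have a large effect on
the law. Our first problem is to identify these terms, and with them the
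higher cumulants and the true distance to the normal law. Our second problem
is to find the probability of deviations far beyond the standard deviation.

The existing results rest on one reduction. It is shown in \cite{MRW} that
$\cL_\ell-\E\cL_\ell$ differs by $O(1)$ in $L^2$ from a multiple of the sample
trispectrum, that is, of the integral of the fourth Hermite polynomial of the
field. The trispectrum is asymptotically normal \cite{MW}. This gives the
rate $(\log\ell)^{-1/2}$ in Wasserstein distance and $(\log\ell)^{-1/4}$ in
Kolmogorov distance. Macci, Rossi and Todino \cite{MRT} deduced a moderate
deviation principle up to $o(\sqrt{\log\log\ell})$ standard deviations. They
obtained Cram\'er--Petrov estimates for the trispectrum, and left open whether
such expansions hold for the nodal length \cite[Remark~4.2]{MRT}. An error of
order one changes the ratios that these expansions describe, so the reduction
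cannot decide the question.

Cumulants of all orders of nodal volumes were analyzed by Ancona, Gass,
Letendre and Stecconi \cite{AGLS}. Their asymptotics require at least a
square-integrable covariance, whereas ours decays like the inverse square root
of the distance. Recent work on random waves concerns variances \cite{ST},
central limit theorems for other local functionals \cite{Grotto}, and Gaussian
scaling limits \cite{GPS}. On the torus the fourth chaos of the nodal length
is asymptotically a quadratic form in finitely many Gaussian variables, and
the limit is not normal \cite{MPRW}.

We show that a quadratic form is also present on the sphere, underneath the
normal limit. It has infinitely many modes, namely the spherical harmonic
components of the square of the field. Every mode shortens the nodal set when
it is excited. The five lowest modes have the largest weight, and they turn
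the lower tail from Gaussian to exponential.

The method comes from Assaad's work on quadratic variations of rough
generalized Hermite processes \cite{Assaad}. There a statistic is split into
an active non-Gaussian sector and a bulk. The bulk is shown to be Gaussian and
independent of the active sector by giving a charge to each port of a diagram,
reducing all multiscale configurations to partitions of the vertices, and
counting the charge that leaves each cell. For random waves in dimension two a
port has charge $1/4$, so four ports are critical and six leave a margin. Two
further ingredients are needed here. The active sector and part of the bulk
lie in the same chaos, and we separate them by rotation invariance. The nodal
length is also a nonsmooth functional with infinitely many chaoses, so we need
a smoothing estimate with controlled growth in $L^p$.
Section~\ref{sec:strategy} explains how these steps fit together.

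\section{Model and notation}

Let $\dd x$ be the uniform probability measure on $\mathbb S^2$, and put
\[
 n=2\ell+1,\qquad \lambda=\ell(\ell+1),\qquad \nu=\sqrt{\lambda/2}.
\]
Let $\cH\subset L^2(\dd x)$ be the $n$-dimensional space of real spherical
harmonics of degree $\ell$, and let $W$ be a standard Gaussian vector in
$\cH$. The random spherical harmonic is $T=W/\sqrt n$. Its covariance is the
Legendre polynomial $P_\ell(x\cdot y)$. We write
\[
 \cL=\cL_\ell=\operatorname{length}\{T=0\},\qquad
 m_\ell=\E\cL=2\pi\nu,\qquad X=\cL-m_\ell.
\]
In a measurable orthonormal frame, set
\[
 \xi(x)=(\xi_0,\xi')=(T(x),\nu^{-1}\nabla T(x))\in\R\times\R^2,
 \qquad \eta(x)=\nu^{-2}\nabla^2T(x).
\]
The vector $\xi(x)$ is standard Gaussian, so
$\xi_a(x)=\langle W,e_a(x)\rangle$ with $e_0(x),e_1(x),e_2(x)$ orthonormal.
Let $\dist$ be the spherical distance modulo the antipodal map, and put
\[
 \rho(x,y)=(1+\ell\dist(x,y))^{-1/2}.
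\]
Lemma~\ref{lem:subspaces} contains the classical bound
\begin{equation}
 |\langle e_a(x),e_b(y)\rangle|\le C\rho(x,y).
 \label{eq:correlation}
\end{equation}

We follow \cite{NP} for multiple integrals $I_q$, contractions $\otimes_r$,
the gradient $D$ in the variable $W$, and the Ornstein--Uhlenbeck generator
$L$. The semigroup is $U_t=e^{tL}$. The projection of $Y$ on the $q$th chaos
is $Y[q]$, and $Y[\ge6]=\sum_{q\ge6}Y[q]$. Tensors carry the Hilbert--Schmidt
norm unless the operator norm is indicated. For $p\ge2$ we use
hypercontractivity, $\|Y\|_p\le p^{q/2}\|Y\|_2$ for Hilbert-valued polynomials
of degree at most $q$, and the Poincar\'e inequality \cite{Pisier}
\begin{equation}
 \|Y-\E Y\|_p\le C\sqrt p\,\|DY\|_p.
 \label{eq:poincare}
\end{equation}

Throughout, $\ell$ is large and $C$ is an absolute constant whose value may
change. We write
\[
 Y\prec\varepsilon\quad\text{if}\quad
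 \|Y\|_p\le(Cp\log\ell)^C\varepsilon\quad\text{for all }p\ge2.
\]
By H\"older's inequality two such bounds may be multiplied. Finally, $\Phi$ is
the standard normal distribution function and $\overline\Phi=1-\Phi$.

\subsection{Constants}

Put $a_j=4^{-j}\binom{2j}j$, so that $a_j=(\pi j)^{-1/2}(1+O(1/j))$. For
$j\ge1$ define
\begin{equation}
 d_j=4j+1,\qquad w_j=\frac{\pi}{8\sqrt2}\,a_{j-1}a_{j+1}.
 \label{eq:weights}
\end{equation}
The weights $w_j$ decrease strictly, and $2d_jw_j^2=1/(16j)+O(j^{-2})$. With
$J=\lfloor\ell^{1/20}\rfloor$, formula \eqref{eq:variance} gives
\[
 \sigma^2:=V-2\sum_{j\le J}d_jw_j^2=\frac9{320}\log\ell+O(1).
\]
Our comparison variable is
\begin{equation}
 \Xi=\sigma Z-\sum_{j=1}^Jw_j\bigl(\chi^2_{d_j}-d_j\bigr),
 \label{eq:Xi}
\end{equation}
where $Z$ is standard normal, $\chi^2_{d_j}$ is chi-square with $d_j$ degrees
of freedom, and all these variables are independent. Set
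\[
 s_*=\frac1{2w_1}=\frac{32\sqrt2}{3\pi},\qquad
 x_*=\frac{s_*}{32}=\frac{\sqrt2}{3\pi},
\]
and, for $\operatorname{Re}s>-s_*$,
\begin{equation}
 \Psi(s)=\prod_{j\ge1}
 \Bigl[(1+2w_js)^{-1/2}e^{w_js-w_j^2s^2}\Bigr]^{d_j}.
 \label{eq:Psi}
\end{equation}
If $\Psi_J$ denotes the product over $j\le J$, then
\begin{equation}
 \E e^{s\Xi}=e^{Vs^2/2}\Psi_J(s),\qquad
 \Psi_J=\Psi+O(1/J)\quad\text{locally uniformly}.
 \label{eq:laplace}
\end{equation}
For $|s|<s_*$ one has $\log\Psi(s)=\sum_{r\ge3}\kappa_rs^r/r!$, where
\begin{equation}
 \kappa_r=(-1)^r2^{r-1}(r-1)!\sum_{j\ge1}d_jw_j^r.
 \label{eq:kappa}
\end{equation}

\section{Main results}

\begin{theorem}[The law of the nodal length]
\label{thm:main}
There are absolute constants $C,\delta>0$ such that, for all large $\ell$ and
all $p\ge1$,
\begin{equation}
 \cW_p(\cL_\ell-\E\cL_\ell,\ \Xi)\le Cp^C\ell^{-\delta},
 \label{eq:main}
\end{equation}
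where $\cW_p$ is the $p$-Wasserstein distance between the laws. One may take
$\delta=1/1300$.
\end{theorem}

\begin{corollary}[Cumulants and exact normal approximation]
\label{cor:cumulants}
For every $r\ge3$, the $r$th cumulant of $\cL_\ell$ equals
$\kappa_r+O_r(\ell^{-\delta/2})$. Uniformly in $x\in\R$,
\begin{equation}
 \P(X\le x\sqrt V)
 =\Phi(x)-\frac{\kappa_3}{6V^{3/2}}(x^2-1)\Phi'(x)+O(V^{-2}).
 \label{eq:edgeworth}
\end{equation}
The Kolmogorov and Wasserstein distances to the normal law satisfy
\[
 d_{\rm Kol}(X/\sqrt V,Z)\sim\frac{|\kappa_3|}{6\sqrt{2\pi}}\,V^{-3/2},
 \qquad
 \cW_1(X/\sqrt V,Z)\sim\frac{2|\kappa_3|}{3\sqrt{2\pi e}}\,V^{-3/2}.
\]
\end{corollary}

\begin{theorem}[Sharp tails]
\label{thm:tails}
There is an absolute constant $c>0$ such that
\begin{equation}
 \P(\pm X>y)=\P(\pm\Xi>y)\bigl(1+O(\ell^{-c})\bigr),
 \qquad 0\le y\le\ell^c.
 \label{eq:ratio}
\end{equation}
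For fixed $M,\varepsilon>0$, the following hold as $\ell\to\infty$.
\begin{enumerate}
\item \emph{Cram\'er--Petrov zone.} One has
\begin{equation}
 \frac{\P(\pm X>y)}{\overline\Phi(y/\sqrt V)}
 =\Psi(\pm y/V)\bigl(1+O(V^{-1/2})\bigr),
 \label{eq:cramer}
\end{equation}
uniformly for $0\le y\le MV$ with the upper sign, and for
$0\le y\le(s_*-\varepsilon)V$ with the lower sign.
\item \emph{Exponential lower tail.} Uniformly for
$(s_*+\varepsilon)V\le y\le\ell^c$,
\begin{equation}
 \P(X<-y)\sim C_*\,(y-s_*V)^{3/2}e^{-s_*y+s_*^2V/2},
 \label{eq:lower}
\end{equation}
where
$C_*=\frac{4s_*^{3/2}}{3\sqrt\pi}\lim_{s\downarrow-s_*}(1+s/s_*)^{5/2}\Psi(s)
\in(0,\infty)$.
\item \emph{Far upper tail.} If $y/\sqrt V\to\infty$ and $y\le\ell^c$, then
\begin{equation}
 \log\P(X>y)\sim-\frac{16y^2}{\log(\ell/y^2)}.
 \label{eq:upper}
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}[Large deviations with a phase transition]
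\label{cor:ldp}
The variables $(\cL_\ell-\E\cL_\ell)/\log\ell$ satisfy the large deviation
principle at speed $\log\ell$ with rate function
\[
 I(x)=\begin{cases}16x^2,&x\ge-x_*,\\
 32x_*|x|-16x_*^2,&x\le-x_*.\end{cases}
\]
\end{corollary}

Formula \eqref{eq:cramer} has the form familiar from mod-Gaussian convergence
\cite{FMN}, with limiting function $\Psi$. The transition at $-x_*$ comes from
the first singularity of $\Psi$, that is, from the variable $\chi_5^2$ in
\eqref{eq:Xi}.

\section{Strategy of the proofs and technical inputs}
\label{sec:strategy}

Fix for the rest of the paper
\[
 t=J^{-1/2},\qquad S=U_t\cL[\ge6].
\]
We prove that $X=Q(\zeta)+B_4+S$ up to a small remainder. Here $\zeta$ is a
vector of $O(J^2)$ second-chaos variables, $Q$ is the centered quadratic form
underlying \eqref{eq:Xi}, and $B_4$ belongs to the fourth chaos.

\paragraph{The active sector.}
The kernel of $\cL[4]$ is a rotation-invariant operator on symmetric matrices.
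Proposition~\ref{prop:spectrum} computes all its eigenvalues.
Proposition~\ref{prop:split} removes the first $J$ eigenspaces and shows that
the remaining variable $B_4$ has a small Hessian.

\paragraph{The higher chaoses.}
Proposition~\ref{prop:hessian} shows that $S$ also has a small Hessian. This
is where we use the charge count and the reduction to partition faces of
\cite{Assaad}. The number of vertices must be allowed to grow with $\ell$, so
we track the dependence of all constants on it.
Proposition~\ref{prop:smoothing} shows that $\cL[\ge6]-S$ is small. It relies
on the local geometric estimates of Appendix~\ref{app:local}.

\paragraph{Coupling and tails.}
Small Hessians make the Stein kernel of $(\zeta,B_4+S)$ nearly constant. The
transport inequality of Appendix~\ref{app:transport} then couples this vector
with independent Gaussian variables, which proves Theorem~\ref{thm:main}.
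Taking $p$ to be a small power of $\ell$ reduces the other results to
computations with $\Xi$.

\section{Chaos decomposition and the active sector}

For $y=(y_0,y')\in\R\times\R^2$ and a standard Gaussian vector $Z'$ in $\R^2$,
put
\[
 F(y)=\sqrt{2/\pi}\,e^{-y_0^2/2}\,\E|y'+Z'|,
 \qquad F_t(y)=F\bigl(y/\sqrt{e^{2t}-1}\bigr).
\]
Let $F^{[q]}$ be the homogeneous term of degree $q$ in the Taylor series of
$F$. Since $\sqrt{2/\pi}\,\E|y'+Z'|=1+|y'|^2/4-|y'|^4/64+\cdots$, we have
\begin{equation}
 F^{[2]}=-\frac{y_0^2}2+\frac{|y'|^2}4,\qquad
 F^{[4]}=\frac{y_0^4}8-\frac{y_0^2|y'|^2}8-\frac{|y'|^4}{64}.
 \label{eq:taylor}
\end{equation}
The next lemma includes the chaos expansion used in \cite{MRW}. Colons denote
Wick ordering.

\begin{lemma}[The smoothed nodal length]
\label{lem:mehler}
One has $\cL[q]=m_\ell\int{:}F^{[q]}(\xi(x)){:}\dd x$ and
$X=\cL[4]+\cL[\ge6]$. Moreover $S=m_\ell\int h(\xi(x))\dd x$, where $h$ has
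Hermite rank at least six and, for every multi-index $\alpha$,
\begin{equation}
 |\partial^\alpha h(y)|\le C\,\alpha!\,t^{-(|\alpha|+1)/2}(1+|y|)^4.
 \label{eq:derivatives}
\end{equation}
\end{lemma}

\begin{proof}
By Mehler's formula, $U_t\cL$ is the mean nodal length of
$e^{-t}T+\sqrt{1-e^{-2t}}\,T'$ given $T$, where $T'$ is an independent copy.
The Kac--Rice formula \cite[Chapter~6]{AW} gives
$U_t\cL=m_\ell\int F_t(\xi(x))\dd x$. Indeed, $F_t(y)$ is the integral of
$2\delta_0(z_0)|z'|$ against the Gaussian density with mean $e^{-t}y$ and
covariance $(1-e^{-2t})I$.

The same description gives $\E F_t(\xi+y)=F(e^{-t}y)$. Hence the $q$th Hermite
component of $F_t$ is $e^{-qt}{:}F^{[q]}{:}$, and the formula for $\cL[q]$
follows. Odd terms vanish because $F$ is even. Green's formula gives
$\int|\xi'|^2=2\int\xi_0^2$, so $\cL[2]=0$.

Let $h$ be $F_t$ minus its components of order at most four. The function $F$
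is entire, and $|F(y+iv)|\le Ce^{|v|^2/2}(1+|y|)$ for real $y,v$. Cauchy's
estimates and $e^{2t}-1\ge t$ give \eqref{eq:derivatives}.
\end{proof}

Write $\cL[4]=I_4(f)$ with $f$ symmetric. We regard a symmetric $4$-tensor as
a self-adjoint operator on the space $\Sym^2\cH$ of symmetric matrices. The
Clebsch--Gordan decomposition is
\[
 \Sym^2\cH=\bigoplus_{j=0}^\ell\mathcal V_j,
\]
where $\mathcal V_j$ is equivalent, under rotations, to the space of harmonics
of degree $2j$. Thus $\dim\mathcal V_j=4j+1$. The tensor $f$ is rotation
invariant, so Schur's lemma gives $f=\sum_j\mu_j\Pi_j$, where $\Pi_j$ is the
projection on $\mathcal V_j$.

\begin{proposition}[Exact spectrum of the fourth chaos]
\label{prop:spectrum}
Let $0\le j\le\ell$, $\omega=2j(2j+1)$ and $r=\omega/\lambda$. Then
\begin{equation}
 3\mu_j=m_\ell\,\frac{a_j^2\,a_{\ell-j}}{(2\ell+2j+1)\,a_{\ell+j}}
 \left[\frac{r(4-r)}{32}-\frac{\omega}{16(\omega-2)}\right].
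 \label{eq:spectrum}
\end{equation}
In particular $\mu_0=0$, and
\begin{equation}
 |\mu_j|\le C(j^{-1}+\ell^{-1/2})\quad(1\le j\le\ell),\qquad
 6\mu_j=-w_j+O(1/\ell)\quad(1\le j\le J).
 \label{eq:mu}
\end{equation}
\end{proposition}

\begin{proof}
For $A\in\Sym^2\cH$ put $M_{ab}(x)=\langle Ae_a(x),e_b(x)\rangle$. Let
$u=M_{00}$ and $\beta=(M_{01},M_{02})$. Let $\tau$ and $\Theta$ be the trace
and the trace-free part of $(M_{ab})_{a,b\in\{1,2\}}$. Polarizing
\eqref{eq:taylor} gives
\begin{equation}
 3\langle fA,A\rangle=m_\ell\int\Bigl(\frac38u^2-\frac18u\tau
 -\frac14|\beta|^2-\frac1{32}\tau^2-\frac1{32}|\Theta|^2\Bigr)\dd x.
 \label{eq:form}
\end{equation}
We claim that
\begin{equation}
 \beta=\frac{\nabla u}{2\nu},\qquad
 \tau=2u+\frac{\Delta u}\lambda,\qquad \dv\Theta=-\nabla u.
 \label{eq:conservation}
\end{equation}
By linearity it suffices to consider $A$ positive of rank one. Then $u=g^2$
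with $g\in\cH$, and
\[
 \beta=\nu^{-1}g\nabla g,\qquad \tau=\nu^{-2}|\nabla g|^2,\qquad
 \Theta=\nu^{-2}\bigl(\nabla g\otimes\nabla g-\tfrac12|\nabla g|^2I\bigr).
\]
Here $\dv\Theta=\nu^{-2}\Delta g\,\nabla g$, and \eqref{eq:conservation}
follows from $\Delta g=-\lambda g$.

Now let $A$ be a unit vector of $\mathcal V_j$. The map $A\mapsto u$ commutes
with rotations, so $\Delta u=-\omega u$. Hence $\tau=(2-r)u$ and
$\int|\beta|^2=\frac r2\int u^2$. By the Ricci and Bochner identities, the
trace-free Hessian $H$ of $u$ satisfies
\[
 \dv H=-\frac{\omega-2}2\nabla u,\qquad
 \int|H|^2=\frac{\omega(\omega-2)}2\int u^2.
\]
The symmetric tensor $\Theta-2H/(\omega-2)$ is therefore trace-free and
divergence-free. It is the real part of a holomorphic quadratic differential
on the sphere, so it vanishes. Thus
$\int|\Theta|^2=\frac{2\omega}{\omega-2}\int u^2$, and the integral in
\eqref{eq:form} equals $\int u^2$ times the bracket in \eqref{eq:spectrum}.

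The map $A\mapsto u$ composed with its adjoint is the integral operator with
kernel $P_\ell(x\cdot y)^2$. The Funk--Hecke formula and Adams' formula
\cite{Adams} give
\[
 \int u^2\dd x=\frac12\int_{-1}^1P_\ell(z)^2P_{2j}(z)\dd z
 =\frac{a_j^2\,a_{\ell-j}}{(2\ell+2j+1)\,a_{\ell+j}}.
\]
This proves \eqref{eq:spectrum}. The bounds \eqref{eq:mu} follow from
$0\le r\le4$, the asymptotics of $a_j$, and the identity
$a_j^2\,\omega/(\omega-2)=a_{j-1}a_{j+1}$.
\end{proof}

\begin{remark}[Two consistency checks]
Formula \eqref{eq:spectrum} holds for every $\ell\ge1$. For $\ell=1$ it gives
$f=0$, as it must, since the nodal set is a great circle. For large $\ell$,
the terms of $\Var\cL[4]=24\sum d_j\mu_j^2$ behave like $1/(48j)$ when
$1\ll j\ll\ell$, and like $1/(96(\ell-j))$ when $1\ll\ell-j\ll\ell$. The sum
$1/48+1/96$ is Wigman's constant $1/32$.
\end{remark}

Let $\mathcal A$ be a union of orthonormal bases of
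$\mathcal V_1,\ldots,\mathcal V_J$, so that $|\mathcal A|\le5J^2$. For
$A\in\mathcal A\cap\mathcal V_j$ write $\mu_A=\mu_j$ and $w_A=w_j$. Define
\begin{gather*}
 \zeta_A=I_2(A)/\sqrt2,\qquad
 Q(\zeta)=-\sum_{A\in\mathcal A}w_A(\zeta_A^2-1),\\
 f_*=3\Sym\sum_{A\in\mathcal A}\mu_A\,A\otimes A,\qquad
 b=f-f_*,\qquad B_4=I_4(b).
\end{gather*}
The factor $3$ accounts for the three pairings of four indices.

\begin{proposition}[Splitting of the fourth chaos]
\label{prop:split}
One has
\begin{equation}
 \cL[4]-B_4-Q(\zeta)\prec J^{-9},\qquad
 \|\cL[4]-B_4\|_2^2\le\frac3{320}\log\ell+O(1).
 \label{eq:split}
\end{equation}
Moreover, uniformly in $A\in\mathcal A$, one has $|D\zeta_A|+|DB_4|\prec1$ and
\begin{equation}
 \|D^2\zeta_A\|_\op\prec J^{-9},\qquad
 \|D^2B_4\|_\op\prec J^{-1/2},\qquad
 \langle DB_4,D\zeta_A\rangle\prec J^{-9}.
 \label{eq:fourth}
\end{equation}
\end{proposition}

\begin{proof}
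Recall that $\ell\ge J^{20}$. Schur's lemma and a comparison of traces give
\begin{equation}
 \sum_{A\in\mathcal A\cap\mathcal V_j}A^2=\frac{d_j}nI.
 \label{eq:schur}
\end{equation}
Hence $\|A\|_\op\le C\sqrt{J/\ell}$, which proves the first bound in
\eqref{eq:fourth}. The product formula and \eqref{eq:schur} yield
\[
 I_4(f_*)=\sum_A6\mu_A(\zeta_A^2-1)
 -\frac{12}n\Bigl(\sum_{j\le J}d_j\mu_j\Bigr)(|W|^2-n).
\]
By \eqref{eq:mu}, the last term is $\prec J/\sqrt\ell$, and replacing $6\mu_A$
by $-w_A$ costs $\prec J^2/\ell$. Also
$\|I_4(f_*)\|_2^2\le216\sum_{j\le J}d_j\mu_j^2=\frac3{16}\log J+O(1)$. This
proves \eqref{eq:split}.

As an operator on symmetric matrices,
\[
 f_*=\sum_{j\le J}\mu_j\Pi_j+2\mathcal E,\qquad
 \mathcal E(M)=\sum_A\mu_A\,AMA.
\]
Since $|\Tr(AMAM)|\le\Tr(A^2M^2)$, identity \eqref{eq:schur} gives
$\|\mathcal E\|_\op\le CJ/\ell$. Using \eqref{eq:mu}, $\mu_0=0$ and
$24\|f\|^2\le V$, we obtain
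\[
 \|b\|_\op\le C/J,\qquad \|bA\|\le CJ/\ell\quad(A\in\mathcal A),\qquad
 \|b\|\le4\|f\|\le C\sqrt{\log\ell}.
\]
The gradient bounds now follow from hypercontractivity.

The tensor $b$ is rotation invariant, so $b\otimes_3b=\|b\|^2I/n$ by Schur's
lemma. Therefore
\[
 \|b\otimes_1b\|=\|b\otimes_3b\|=\|b\|^2/\sqrt n,\qquad
 \|b\otimes_2b\|\le\|b\|_\op\|b\|.
\]
By the product formula, the chaos kernels of the random matrix $(D^2B_4)^2$
are fixed multiples of partial symmetrizations of these three contractions.
Hence $\|D^2B_4\|_\op^2\le\|(D^2B_4)^2\|\prec1/J$. Finally,
\[
 \langle DB_4,D\zeta_A\rangle
 =4\sqrt2\,\bigl[I_4(b\otimes_1A)+3I_2(bA)\bigr],
\]
and $\|b\otimes_1A\|\le\|b\|\,\|A\|_\op$. This proves the last bound.
\end{proof}

\section{Charged power counting for the higher chaoses}

In this section a diagram is a loopless multigraph $G$ on $\{1,\ldots,v\}$.
Let $\rho_G(x_1,\ldots,x_v)$ be the product of $\rho(x_i,x_k)$ over its edges
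$\{i,k\}$. The first lemma is a version for smooth functions of the moment
bounds that go back to Taqqu \cite{Taqqu}.

\begin{lemma}[Finite diagram bound]
\label{lem:diagram}
Let $v\ge2$, and let $h_1,\ldots,h_v$ be second partial derivatives of $h$.
Then
\[
 \Bigl|\E\prod_{i=1}^vh_i(\xi(x_i))\Bigr|
 \le(Cv)^{Cv}t^{-6v}\sum_G\rho_G(x_1,\ldots,x_v),
\]
where $G$ ranges over the diagrams with at most $4v$ edges and all degrees at
least four.
\end{lemma}

\begin{proof}
Let $\gamma$ be the standard Gaussian measure on $\R^3$. For functions on
$\R^3$ put
\[
 \|g\|_{(m)}=\max_{|\alpha|\le m}\|\partial^\alpha g\|_{L^v(\gamma)},\qquad
 R_ag=\int_0^\infty e^{-s}U_s\partial_ag\dd s.
\]
Each of $R_a$ and $\partial_a$ lowers the Hermite rank by at most one, and is
a contraction from the norm $\|\cdot\|_{(m+1)}$ to the norm
$\|\cdot\|_{(m)}$. If $g_i$ is centered, then
$g_i=\sum_a(y_a-\partial_a)R_ag_i$. Gaussian integration by parts gives
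\begin{equation}
 \E\prod_kg_k=\sum_{k\ne i}\sum_{a,a'}
 \langle e_a(x_i),e_{a'}(x_k)\rangle\,
 \E\Bigl[(R_ag_i)(\partial_{a'}g_k)\prod_{m\ne i,k}g_m\Bigr],
 \label{eq:ibp}
\end{equation}
where the function at vertex $m$ is evaluated at $\xi(x_m)$. We record each
term by adding the edge $\{i,k\}$.

Start from $g_i=h_i$, which has rank at least four, and from the empty
diagram. A vertex of degree less than four still carries a centered function,
so \eqref{eq:ibp} applies there. After at most $4v$ steps all degrees are at
least four, and there are at most $(9v)^{4v}$ terms. By
\eqref{eq:correlation} and H\"older's inequality, a term with diagram $G$ and
degrees $m_i$ is at most $C^v\rho_G\prod_i\|h_i\|_{(m_i)}$. Estimate
\eqref{eq:derivatives} gives
$\|h_i\|_{(m)}\le Cv^2(m+2)!\,t^{-(m+3)/2}$. Since $\sum_im_i\le8v$, the
lemma follows.
\end{proof}

Each edge has two ports, and we give each port the charge $1/4$. For a set
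$\mathcal U$ of vertices, let $\mathfrak q(\mathcal U)$ be the total charge of
its ports on edges that leave $\mathcal U$. The next lemma is the spherical
form of the reduction to partition faces in \cite{Assaad}.

\begin{lemma}[Partition faces]
\label{lem:faces}
Let $G$ have at most $5v$ edges. For a partition $\cP$ of its vertices, put
\begin{equation}
 \mathfrak d(\cP)=\sum_{\mathcal U\in\cP}
 \bigl(|\mathcal U|-2+\mathfrak q(\mathcal U)\bigr).
 \label{eq:deficit}
\end{equation}
Then
$\ell^v\int\rho_G\dd x_1\cdots\dd x_v
\le(Cv\log\ell)^v\,\ell^{-\min_\cP\mathfrak d(\cP)}$.
\end{lemma}

\begin{proof}
Put $j_*=\lceil\log_2(2\ell)\rceil$. Given the points, label each pair
$\{i,k\}$ by the least integer $j(i,k)\ge0$ such that
$\ell\dist(x_i,x_k)\le2^{j(i,k)}$. All labels are at most $j_*$, and
$\rho(x_i,x_k)\le C2^{-j(i,k)/2}$. Choose a minimal spanning tree of the
complete graph for these labels. Let $\cP_j$ be the partition into the
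components formed by the tree edges of label at most $j$.

By minimality, two vertices in different cells of $\cP_j$ have label greater
than $j$. If $e(\cP)$ is the number of edges of $G$ cut by $\cP$, it follows
that
\[
 \rho_G\le C^v\prod_{0\le j<j_*}2^{-e(\cP_j)/2}.
\]
Exactly $v-|\cP_j|$ tree edges have label at most $j$. Integrating from the
leaves, we see that the configurations with a given labelled tree have measure
at most
\[
 \prod_{\{i,k\}\text{ in the tree}}C4^{j(i,k)-j_*}
 \le C^v\prod_{0\le j<j_*}2^{-2(v-|\cP_j|)}.
\]
Counting ports gives the cut identity
$e(\cP)/2=\sum_{\mathcal U\in\cP}\mathfrak q(\mathcal U)$. Hence
\[
 2(v-|\cP|)+e(\cP)/2=v+\mathfrak d(\cP)\ge0.
\]
Since $2^{j_*}\ge\ell$, one labelled tree contributes at most
$C^v\ell^{-v-\min\mathfrak d}$. There are at most $v^{v}(j_*+1)^{v}$ labelled
trees.
\end{proof}

\begin{proposition}[Small Hessian]
\label{prop:hessian}
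One has $\|D^2S\|_\op\prec J^{-2}$ and $|DS|\prec J^{1/4}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mehler},
\[
 D^2S=m_\ell\sum_{a,a'}\int
 \partial_a\partial_{a'}h(\xi(x))\,e_a(x)\otimes e_{a'}(x)\dd x.
\]
Let $v\ge4$ be even and expand $\E\Tr(D^2S)^v$. The trace produces a cycle of
scalar products through all $v$ vertices. Lemma~\ref{lem:diagram} adds at
least four ports at every vertex. There are at most $(Cv)^{Cv}$ resulting
diagrams, so
\[
 \E\|D^2S\|_\op^v\le\E\Tr(D^2S)^v
 \le(Cv)^{Cv}t^{-6v}\max_G\,\ell^v\!\int\rho_G.
\]
Here $G$ has at most $5v$ edges, has all degrees at least six, and contains a
spanning cycle.

Consider a cell $\mathcal U$ in \eqref{eq:deficit}. If $|\mathcal U|=1$, then
$\mathfrak q(\mathcal U)\ge3/2$, and the cell contributes at least $1/2$. If
$|\mathcal U|=2$, at least two edges of the cycle leave it, and it again
contributes at least $1/2$. If $|\mathcal U|\ge3$, it contributes at least
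$|\mathcal U|-2\ge|\mathcal U|/3$. Thus $\mathfrak d(\cP)\ge v/4$ for every
partition. Lemma~\ref{lem:faces} gives
\[
 \|D^2S\|_\op\prec t^{-6}\ell^{-1/4}\le J^{-2}.
\]

Next, $\E|DS|^2=\sum_{q\ge6}qe^{-2qt}\Var\cL[q]\le V/t$. The gradient of
$|DS|$ is bounded by $\|D^2S\|_\op$, so \eqref{eq:poincare} gives
$|DS|\prec t^{-1/2}=J^{1/4}$.
\end{proof}

\section{Removal of the smoothing}

Let $N\ge1$. For $z\in\mathbb S^2$, let $\pi_z$ be the projection of $\cH$ on
the harmonics of azimuthal order at most $N$ about the axis $z$. We call a
random variable \emph{local at $z$} if it is a function of $\pi_zW$. By
Lemma~\ref{lem:subspaces},
\begin{equation}
 \int\pi_z\dd z\le\frac{2N+1}nI,\qquad
 \|\pi_z\pi_{z'}\|_\op\le CN^{3/2}\rho(z,z').
 \label{eq:projections}
\end{equation}

\begin{lemma}[Averages of local variables]
\label{lem:average}
Let $G_z\ge0$ be local at $z$ and jointly measurable. For $p\ge2$,
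\[
 \Bigl\|\int G_z\dd z\Bigr\|_p
 \le2\sup_z\E G_z+Cp\sqrt{N/\ell}\,\sup_z\|G_z\|_{2p}.
\]
\end{lemma}

\begin{proof}
We use the geometric Brascamp--Lieb inequality \cite{Barthe} in Gaussian form:
if $\pi_i$ are orthogonal projections, $c_i>0$ and $\sum c_i\pi_i\le I$, then
\[
 \E\prod_i\phi_i(\pi_iW)^{c_i}\le\prod_i\bigl(\E\phi_i(\pi_iW)\bigr)^{c_i}
 \qquad(\phi_i\ge0).
\]
The usual statement has $\sum c_i\pi_i=I$; one reduces to it by adding
projections that carry constant functions.

Put $\theta=2(2N+1)/n$ and $g_z=\min\{G_z/M,1\}$, where $M>0$. Sample
independent uniform points $z_1,z_2,\ldots$. By \eqref{eq:projections}, almost
surely $(k\theta)^{-1}\sum_{i\le k}\pi_{z_i}\le I$ for large $k$. Apply the
inequality with $\phi_i=e^{g_{z_i}}\le1+2g_{z_i}$ and let $k\to\infty$. The law
of large numbers gives
\[
 \E\exp\Bigl(\theta^{-1}\!\int g_z\dd z\Bigr)
 \le\exp\bigl(2\theta^{-1}\sup_z\E g_z\bigr).
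\]
Hence $\|\int g_z\dd z\|_p\le2\sup_z\E g_z+p\theta$. Now use
$G_z\le Mg_z+G_z^2/M$ with $M=\theta^{-1/2}\sup_z\|G_z\|_{2p}$.
\end{proof}

Let $W'$ be an independent copy of $W$, and let $\E'$ denote integration in
$W'$. For $0<u<1$ and $Y\in L^2$ put
\[
 W_u=\sqrt{1-u}\,W+\sqrt u\,W',\qquad
 K_uY=\E'\bigl[Y(W_u)\,{:}W'^{\otimes6}{:}\bigr]\in\cH^{\otimes6}.
\]
Bessel's inequality in $W'$ gives, for $p\ge2$,
\begin{equation}
 \|K_uY\|_p\le C\min\bigl\{\|Y\|_p,\ \|Y(W_u)-Y(W)\|_p\bigr\}.
 \label{eq:bessel}
\end{equation}
The idea of exploiting Hermite rank in $L^p$ through tensor-valued derivatives
comes from \cite{JN,NN}, where Meyer's inequalities are used. The following
substitute has an explicit constant.

\begin{lemma}[Reproducing bound]
\label{lem:reproducing}
For $p\ge2$ and $Y\in L^p$,
\[
 \|Y[\ge6]\|_p\le Cp^3\int_0^1\|K_uY\|_p\frac{\dd u}u.
\]
If $Y$ is local at $z$, then $K_uY$ is local at $z$ and takes values in
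$(\pi_z\cH)^{\otimes6}$.
\end{lemma}

\begin{proof}
The operator $K_u$ vanishes on the chaoses of order less than six. On the
chaos of order $q\ge6$, integration by parts and Mehler's formula give
$K_u=u^3(1-u)^{(q-6)/2}D^6$. This proves the second assertion. Since
$\int_0^1u^5(1-u)^{q-6}\dd u=5!\,(q-6)!/q!$, it also gives, for $Y'\in L^2$,
\[
 \E\bigl[Y[\ge6]\,Y'\bigr]
 =\frac1{5!}\int_0^1\E\langle K_uY,K_uY'\rangle\frac{\dd u}u.
\]
The expectation under the integral equals
$\E[Y'(W_u)\langle K_uY,{:}W'^{\otimes6}{:}\rangle]$. By H\"older's inequality
and hypercontractivity in $W'$, it is at most
$Cp^3\|Y'\|_{p/(p-1)}\|K_uY\|_p$. Duality completes the proof.
\end{proof}

\begin{proposition}[Smoothing error]
\label{prop:smoothing}
One has $\cL[\ge6]-S\prec t^{1/32}$.
\end{proposition}

\begin{proof}
Fix $p\ge2$ and take $N=\lceil16p\log\ell\rceil$. Appendix~\ref{app:local}
writes $\cL=\ell\int\Lambda_z\dd z$, where $\Lambda_z$ is a weighted nodal
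length in a cap of radius $1/\ell$. Put
$\widetilde\Lambda_z=\E[\Lambda_z\mid\pi_zW]$. By
Corollary~\ref{cor:local}, for every $r\ge2$,
\begin{equation}
 \|\Lambda_z(W_u)-\Lambda_z(W)\|_r\le Cr\,u^{1/(16r)},\qquad
 \|\Lambda_z-\widetilde\Lambda_z\|_p\le Cp\,\ell^{-2}.
 \label{eq:localinput}
\end{equation}
Set $Y_z=(1-U_t)\widetilde\Lambda_z$ and $Y=\ell\int Y_z\dd z$. By
hypercontractivity, the projection on the chaoses of order at least six has
norm at most $Cp^3$ on $L^p$. Therefore
\[
 \|\cL[\ge6]-S-Y[\ge6]\|_p\le Cp^4/\ell.
\]

The first bound in \eqref{eq:localinput} also holds for $Y_z$. Indeed, both
$U_t$ and $\E[\,\cdot\mid\pi_zW]$ have the form
$\phi\mapsto\E''\phi(AW+\sqrt{I-A^2}\,W'')$ with $0\le A\le I$. If
$(W'',W''_u)$ is an independent copy of $(W,W_u)$, the pair
\[
 \bigl(AW+\sqrt{I-A^2}\,W'',\ AW_u+\sqrt{I-A^2}\,W_u''\bigr)
\]
has the law of $(W,W_u)$, and Jensen's inequality applies. Mehler's formula
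and \eqref{eq:localinput} also give $\|Y_z\|_2\le Ct^{1/32}$. By
\eqref{eq:bessel}, the local variables $G_z=|K_uY_z|^2$ satisfy
\[
 \E G_z\le C\min\{t,u\}^{1/16},\qquad
 \|G_z\|_{2p}\le Cp^2u^{1/(32p)}.
\]

Since $K_uY_z\in(\pi_z\cH)^{\otimes6}$ and
$\int\rho(z,z')^6\dd z'\le C\ell^{-2}$, estimate \eqref{eq:projections} gives
\[
 |K_uY|^2\le\ell^2\iint\|\pi_z\pi_{z'}\|_\op^6\sqrt{G_zG_{z'}}\dd z\dd z'
 \le CN^9\int G_z\dd z.
\]
Lemma~\ref{lem:average} then yields
\[
 \|K_uY\|_p\le(Cp\log\ell)^C
 \bigl(\min\{t,u\}^{1/32}+\ell^{-1/4}u^{1/(64p)}\bigr).
\]
Integrate against $\dd u/u$ and apply Lemma~\ref{lem:reproducing}. The
integrals contribute only factors $C\log\ell$ and $64p$, and
$\ell^{-1/4}\le t^{1/32}$.
\end{proof}

\section{Joint Gaussian approximation of the active sector and the bulk}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $B=B_4+S$. Lemma~\ref{lem:mehler} and Propositions~\ref{prop:split}
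and~\ref{prop:smoothing} give
\begin{equation}
 X-Q(\zeta)-B\prec J^{-1/64}.
 \label{eq:decomposition}
\end{equation}
By \eqref{eq:variance} and the second bound in \eqref{eq:split},
$\widetilde\sigma:=\|B\|_2$ tends to infinity. Distinct chaoses are orthogonal,
so the vector $\mathbf Y=(\zeta,B/\widetilde\sigma)$ has identity covariance.

For centered $Y,Y'$ put $\Gamma(Y,Y')=\langle-DL^{-1}Y,DY'\rangle$. Its mean is
$\E[YY']$, and the matrix $\Gamma_{ik}=\Gamma(\mathbf Y_i,\mathbf Y_k)$
satisfies the Stein identity \eqref{eq:stein}; see \cite{NP}. We argue as in
the second order Poincar\'e inequalities of \cite{Chatterjee,NPR}. One has
\[
 -DL^{-1}Y=\int_0^\infty e^{-s}U_sDY\dd s,\qquad
 -D^2L^{-1}Y=\int_0^\infty e^{-2s}U_sD^2Y\dd s.
\]
Together with \eqref{eq:poincare}, this gives
\[
 \|\Gamma(Y,Y')-\E[YY']\|_p\le C\sqrt p\,
 \Bigl(\bigl\|\|D^2Y\|_\op\bigr\|_{2p}\|DY'\|_{2p}
 +\|DY\|_{2p}\bigl\|\|D^2Y'\|_\op\bigr\|_{2p}\Bigr).
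\]
Insert Propositions~\ref{prop:split} and~\ref{prop:hessian}. For the pair
$(\zeta_A,B_4)$, use instead the last bound of \eqref{eq:fourth}. For either
order of the arguments, we obtain
\[
 \Gamma(\zeta_A,\zeta_{A'})-\mathbf 1_{\{A=A'\}}\prec J^{-9},\qquad
 \Gamma(\zeta_A,B)\prec J^{-2},\qquad
 \Gamma(B,B)-\widetilde\sigma^2\prec J^{-1/4}.
\]
There are $O(J^4)$ entries of the first kind and $O(J^2)$ of the second. Hence
$\|\Gamma-I\|\prec J^{-1/4}$ in Hilbert--Schmidt norm.

Fix $p\ge2$. By Lemma~\ref{lem:transport}, $\mathbf Y$ can be coupled with a
standard Gaussian vector $(\mathbf Z,Z)$ at $L^{2p}$ distance at most
$(Cp\log\ell)^CJ^{-1/4}$. Moreover,
\[
 |Q(\zeta)-Q(\mathbf Z)|\le
 2\Bigl(\sum_Aw_A^2\mathbf Z_A^2\Bigr)^{1/2}|\zeta-\mathbf Z|
 +w_1|\zeta-\mathbf Z|^2,
\]
and $\sum_Aw_A^2\le C\log\ell$. With \eqref{eq:decomposition}, this gives
\[
 \cW_p\bigl(X,\ \widetilde\sigma Z+Q(\mathbf Z)\bigr)
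 \le(Cp\log\ell)^CJ^{-1/64}.
\]
The case $p=2$ compares the two variances and shows that
$|\widetilde\sigma-\sigma|\le(C\log\ell)^CJ^{-1/64}$. Finally,
$\sigma Z+Q(\mathbf Z)$ has the law of $\Xi$, and
$J^{-1/64}\le C\ell^{-1/1280}$. This proves \eqref{eq:main} for $p\ge2$, and
hence for $p\ge1$.
\end{proof}

\section{Sharp tails and exact rates}

We couple $X$ and $\Xi$ through their quantile functions. This coupling is
optimal for every $\cW_p$. Put $\epsilon=\ell^{-\delta/2}$. Markov's
inequality and \eqref{eq:main}, with $p=\ell^{c_1}$ and $c_1>0$ small, give
\begin{equation}
 \P(|X-\Xi|>\epsilon)\le\exp(-\ell^{c_1}).
 \label{eq:coupling}
\end{equation}
The Gaussian summand in \eqref{eq:Xi} gives, for $s>-s_*$ and $u\in\R$,
\begin{equation}
 e^{-Vu^2/2}|\Psi_J(s+iu)|\le\Psi_J(s)e^{-\sigma^2u^2/2},
 \qquad \sigma^2\ge V/2.
 \label{eq:damping}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
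A shift of $\Xi$ by $\pm\epsilon$ is a shift of $Z$ by at most $\epsilon$. The
corresponding likelihood ratio has $L^{1/\epsilon}$ norm at most $e^\epsilon$.
By H\"older's inequality, for every Borel set $E$,
\begin{equation}
 \P(\Xi\in E\pm\epsilon)\le e^\epsilon\,\P(\Xi\in E)^{1-\epsilon}.
 \label{eq:shift}
\end{equation}
The chi-square sum in \eqref{eq:Xi} has modulus at most $2\sqrt V$ with
probability at least $3/4$. Hence $\P(\pm\Xi>y)\ge e^{-C(1+y^2)}$ for all $y$.
Take $c=\frac13\min\{c_1,\delta/2\}$. For $0\le y\le\ell^c$, inequality
\eqref{eq:shift} shows that moving $y$ by $\epsilon$ changes either tail of
$\Xi$ by a factor $1+O(\ell^{-c})$. The probability in \eqref{eq:coupling} is
negligible in comparison. This proves \eqref{eq:ratio}, and it remains to
prove the three assertions for $\Xi$.

\emph{Cram\'er--Petrov zone.} By \eqref{eq:laplace} and Fourier inversion
along the line with real part $s>-s_*$, the density of $\Xi$ at $sV$ is
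\[
 \frac{e^{-s^2V/2}}{2\pi}\int_\R e^{-Vu^2/2}\Psi_J(s+iu)\dd u
 =\frac{e^{-s^2V/2}}{\sqrt{2\pi V}}\bigl(\Psi(s)+O(1/V)\bigr),
\]
locally uniformly in $s$. Here we used Taylor's formula for $|u|\le1$ and
\eqref{eq:damping} for $|u|>1$. Integrate the density of $\pm\Xi$ from $y$ to
$y+\varepsilon V/2$. A centered Gaussian variable of variance $V$, conditioned
to exceed $y\ge0$, exceeds it by $O(\sqrt V)$ on average. Replacing $\Psi(s)$
by $\Psi(\pm y/V)$ therefore costs a relative error $O(V^{-1/2})$. By
Chernoff's bound and \eqref{eq:laplace}, the rest of the tail is
$O(e^{-(y/V+\varepsilon/2)^2V/2})$, which is negligible. This proves
\eqref{eq:cramer}.

\emph{Exponential lower tail.} Write $\Xi=\Xi'-w_1(\chi_5^2-5)$, and define $k$
by $\P(\chi_5^2/2>z)=e^{-z}k(z)$. Then $k(z)\le C(1+|z|)^{3/2}$ on $\R$, and
$k(z)\sim\frac4{3\sqrt\pi}z^{3/2}$ as $z\to\infty$. Since $2w_1s_*=1$,
\[
 \P(\Xi<-y)=e^{-s_*y-5/2}\,\E e^{-s_*\Xi'}\;
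 \widetilde\E\,k\bigl(s_*(y+\Xi')+5/2\bigr),
\]
where $\widetilde\E$ refers to the law tilted by $e^{-s_*\Xi'}$. Because
$w_2<w_1$, the function $\log\E e^{s\Xi'}-Vs^2/2$ converges uniformly on a
complex neighborhood of $-s_*$. Under the tilted law, $\Xi'$ thus has mean
$-s_*V+O(1)$ and variance $V+O(1)$. Consequently
$(y+\Xi')/(y-s_*V)\to1$ in $L^2$, uniformly in the stated range, and the last
factor is asymptotic to $\frac4{3\sqrt\pi}(s_*(y-s_*V))^{3/2}$. Removing the
first factor from \eqref{eq:laplace} gives
\[
 e^{-5/2}\,\E e^{-s_*\Xi'}
 =e^{s_*^2V/2}\lim_{s\downarrow-s_*}(1+s/s_*)^{5/2}\Psi_J(s).
\]
This proves \eqref{eq:lower}.

\emph{Far upper tail.} Let $0<s\le J$. In $\log\Psi_J(s)$, each term with
$j\le s$ equals $-d_jw_j^2s^2+O(s)$, and each term with $j>s$ is $O(s^3/j^2)$.
Hence
\[
 \log\Psi_J(s)=-\frac{s^2}{32}\log(2+s)+O(s^2).
\]
Put $V'=\frac1{32}\log(\ell/y^2)$ and $s=uy/V'$, with $u>0$ fixed. Then
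$s\le J$ and $\log(2+s)=\log y+O(\log\log\ell)$, so
\[
 \frac{V'}{y^2}\log\E\exp\Bigl(\frac{uy}{V'}\,\Xi\Bigr)\longrightarrow
 \frac{u^2}2.
\]
Chernoff's bound at $u=1$ gives
$\limsup(V'/y^2)\log\P(\Xi>y)\le-1/2$. Since $y^2/V'\to\infty$, the same limit
shows that $\Xi/y\to u$ in probability under the law tilted with parameter
$u$. Changing measure with $u>1$ gives the lower limit $-u^2/2$. Letting
$u\downarrow1$ proves \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ldp}]
By \eqref{eq:variance}, \eqref{eq:cramer} and \eqref{eq:lower},
\[
 \frac{\log\P(\pm X>x\log\ell)}{\log\ell}\longrightarrow-I(\pm x),
 \qquad x>0.
\]
For the lower tail at $x=x_*$, this follows from monotonicity. The function $I$
is continuous and strictly monotone on each half-line, so these limits imply
the large deviation principle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cumulants}]
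Hypercontractivity and \eqref{eq:main} give
$\|X\|_r+\|\Xi\|_r\le C_r\sqrt V$. The moments of $X$ and $\Xi$ of order at
most $r$ therefore differ by $O_r(\ell^{-\delta}V^{r})$, and their $r$th
cumulants differ by $O_r(\ell^{-\delta/2})$. For $r\ge3$, the $r$th cumulant
of $\Xi$ is the series \eqref{eq:kappa} truncated at $J$, which is
$\kappa_r+O_r(1/J)$.

The characteristic function of $\Xi$ is $e^{-Vu^2/2}\Psi_J(iu)$. For
$|u|\le1$,
\[
 \Psi_J(iu)=1+\frac{\kappa_3}6(iu)^3+O(u^4+|u|^3/J).
\]
Using \eqref{eq:damping} for $|u|>1$, we get
\[
 \int_\R e^{-Vu^2/2}\Bigl|\Psi_J(iu)-1-\frac{\kappa_3}6(iu)^3\Bigr|
 \frac{\dd u}{|u|}=O(V^{-2}).
\]
Fourier inversion proves \eqref{eq:edgeworth} for $\Xi$. The density of $\Xi$
is bounded by one, so \eqref{eq:coupling} transfers the expansion to $X$.

The Kolmogorov asymptotics follow from
$\max_x|x^2-1|\Phi'(x)=(2\pi)^{-1/2}$. The distance $\cW_1$ is the $L^1$
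distance between distribution functions. Use \eqref{eq:edgeworth} for
$|x|\le V^{1/4}$ and the bounded eighth moment of $X/\sqrt V$ elsewhere. The
total error is $O(V^{-7/4})$, and
$\int|x^2-1|\Phi'(x)\dd x=4/\sqrt{2\pi e}$.
\end{proof}

\section{Scope and conclusion}

Our results concern the whole two-dimensional sphere. The question in
\cite{MRT} is also posed for shrinking caps, and we do not treat that case.
Rotation invariance is lost there, so Proposition~\ref{prop:spectrum} would
need a replacement. The exponents $\delta$ and $c$ are not optimized, and the
tail asymptotics do not reach deviations comparable with the mean. The $O(1)$
term in \eqref{eq:variance} enters our formulas only through $V$, and we have
not evaluated it.

Apart from this one number, the law of the nodal length is explicit up to a
power of $\ell$. The chaoses of order at least six contribute only to its
Gaussian part. The weights \eqref{eq:weights} determine the higher cumulants,
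the rate of normal approximation, the Cram\'er--Petrov correction, and the
point at which the lower tail becomes exponential.

\appendix

\section*{Guide to the appendices}

Appendix~\ref{app:local} proves \eqref{eq:correlation},
\eqref{eq:projections} and \eqref{eq:localinput}.
Appendix~\ref{app:transport} proves the transport inequality used in
Theorem~\ref{thm:main}. Neither appendix relies on the results of the main
text.

\section{Local geometry: subspaces and nodal length in a cap}
\label{app:local}

Let $\mathbb B_z$ be the spherical cap with center $z$ and radius $1/\ell$.

\begin{lemma}[Local subspaces]
\label{lem:subspaces}
The bounds \eqref{eq:correlation} and \eqref{eq:projections} hold. If
$x\in\mathbb B_z$, every component of $\xi(x)$ and $\eta(x)$ has the form
$\langle W,e\rangle$ with $|e|\le C$ and $|e-\pi_ze|\le Ce^{-N}$.
\end{lemma}

\begin{proof}
The operator $\int\pi_z\dd z$ is rotation invariant and has trace at most
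$2N+1$. Schur's lemma gives the first bound in \eqref{eq:projections}.

In the complex harmonic bases about $z$ and $z'$, the matrix of
$\pi_z\pi_{z'}$ consists, up to phases, of the Wigner functions
$d^\ell_{mm'}$ with $|m|,|m'|\le\min\{N,\ell\}$. With $y=z\cdot z'$, these
satisfy
\[
 (\ell+\tfrac12)|d^\ell_{mm'}|^2=(1-y)^\alpha(1+y)^\beta\mathsf p(y)^2,
 \qquad \alpha=|m-m'|,\quad\beta=|m+m'|,
\]
where $\mathsf p$ is an orthonormal Jacobi polynomial with parameters
$\alpha,\beta$. By \cite[Theorem~1]{NEM}, every such polynomial obeys
\[
 \sqrt{1-y^2}\,(1-y)^\alpha(1+y)^\beta\mathsf p(y)^2
 \le\frac{2e}\pi\bigl(2+\sqrt{\alpha^2+\beta^2}\bigr),\qquad |y|\le1.
\]
Each entry is therefore at most $C\sqrt N(\ell\dist(z,z'))^{-1/2}$. The matrix
has size at most $2N+1$ and operator norm at most one. This proves the second
bound in \eqref{eq:projections}.

A harmonic of azimuthal order $m$ vanishes to order $m$ at the pole. Hence the
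vectors $e_a(z)$ have order at most one, and \eqref{eq:correlation} follows
from the case $N=1$. Likewise, the vectors representing $\eta(z)$ have order at
most two. Their norms are bounded, since $\E|\nabla^2T|^2=\lambda^2-\lambda$.

To pass from $z$ to $x$, apply a rotation $e^{s\mathcal R}$ about an axis
orthogonal to $z$, with $|s|\le1/\ell$. The generator $\mathcal R$ has norm
$\ell$ on $\cH$ and changes the azimuthal order by at most one. Expanding the
exponential gives $|e-\pi_ze|\le C\sum_{k\ge N-1}1/k!\le Ce^{-N}$.
\end{proof}

Choose a smooth function $\chi_z(x)\ge0$ of $x\cdot z$, supported in
$\mathbb B_z$, such that
\[
 \int\chi_z(x)\dd z=1,\qquad \chi_z+\ell^{-1}|\nabla\chi_z|\le C\ell^2.
\]
Define $\Lambda_z=\ell^{-1}\int_{\{T=0\}}\chi_z$, where the integral is with
respect to arc length. Then $\cL=\ell\int\Lambda_z\dd z$. The first part of the
next proof is the Crofton--Jensen argument of Donnelly and Fefferman
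\cite{DF}. The second uses a closed Kac--Rice formula of the kind found by
Angst and Poly \cite{AP}.

\begin{lemma}[Moments and stability]
\label{lem:stability}
For $p\ge2$ one has $\|\Lambda_z\|_p\le Cp$. Let $W^*$ be another standard
Gaussian vector of $\cH$ on the same probability space, with associated fields
$\xi^*,\eta^*$. If
$\|(\xi,\eta)(x)-(\xi^*,\eta^*)(x)\|_2\le\varepsilon$ for all
$x\in\mathbb B_z$, then
\[
 \|\Lambda_z(W)-\Lambda_z(W^*)\|_p\le Cp\,\varepsilon^{1/(8p)}.
\]
\end{lemma}

\begin{proof}
Parametrize a great circle that meets $\mathbb B_z$ by arc length, starting in
$\mathbb B_z$. The restriction $g$ of $T$ is a stationary Gaussian
trigonometric polynomial of degree at most $\ell$ and variance one. Hence
$\E|g(s)|^2\le e^{2\ell|\operatorname{Im}s|}$ for complex $s$. Let
$\mathsf n$ be the number of zeros of $g$ in $|s|\le2/\ell$, and let
$\mathsf m$ be the mean of $|g|$ on the circle $|s|=4/\ell$. Jensen's formula
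gives $2^{\mathsf n}\le\mathsf m/|g(0)|$. By Cauchy--Schwarz,
$\E2^{\mathsf n/4}\le C$, and so $\|\mathsf n\|_p\le Cp$. The great circles
that meet $\mathbb B_z$ have measure $O(1/\ell)$. Crofton's formula and
Minkowski's inequality bound the $L^p$ norm of the nodal length in
$\mathbb B_z$ by $Cp/\ell$. This proves the first assertion.

Almost surely $\xi$ has no zero, by Bulinskaya's lemma \cite{AW}. The smooth
vector field $\xi'/|\xi|$ is the inward unit normal on the boundary of
$\{T>0\}$, and
\[
 \nu^{-1}\dv\frac{\xi'}{|\xi|}
 =\frac{\Tr\eta}{|\xi|}-\frac{\xi_0|\xi'|^2+\eta(\xi',\xi')}{|\xi|^3}.
\]
Apply the divergence theorem to $\chi_z\xi'/|\xi|$ on $\{T>0\}$. It expresses
$\Lambda_z$ as the average over $x\in\mathbb B_z$ of
$\mathbf 1_{\{\xi_0>0\}}\psi_x(\xi,\eta)$, where $\psi_x$ is deterministic and
\[
 |\psi_x|\le C(1+|\eta|/|\xi|),\qquad
 |\nabla_{\xi,\eta}\psi_x|\le C(|\xi|^{-1}+|\eta|\,|\xi|^{-2}).
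\]

We may assume $\varepsilon\le1$. Fix $x$ and consider the event
\[
 |(\xi,\eta)-(\xi^*,\eta^*)|\le\sqrt\varepsilon,\qquad
 |\xi_0|\ge2\sqrt\varepsilon.
\]
Its complement has probability at most $C\sqrt\varepsilon$. On the event the
two indicators agree, and the two integrands differ by at most
$C\sqrt\varepsilon\,(|\xi|^{-1}+(1+|\eta|)|\xi|^{-2})$. Since $\xi$ is standard
Gaussian in $\R^3$, we have $|\xi|^{-1}\in L^{5/2}$. By H\"older's inequality,
the last bound has mean $O(\sqrt\varepsilon)$, and both integrands are bounded
in $L^2$. Applying Cauchy--Schwarz on the complement, we find that
$Y=\Lambda_z(W)-\Lambda_z(W^*)$ satisfies $\|Y\|_1\le C\varepsilon^{1/4}$. The
inequality $\|Y\|_p^p\le\|Y\|_1^{1/2}\|Y\|_{2p-1}^{p-1/2}$ and the first
assertion complete the proof.
\end{proof}

\begin{corollary}
\label{cor:local}
For $p\ge2$ and $0<u<1$,
\[
 \|\Lambda_z(W_u)-\Lambda_z(W)\|_p\le Cp\,u^{1/(16p)},\qquad
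 \|\Lambda_z-\E[\Lambda_z\mid\pi_zW]\|_p\le Cp\,e^{-N/(8p)}.
\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:subspaces}, the hypothesis of Lemma~\ref{lem:stability} holds
for $W^*=W_u$ with $\varepsilon=C\sqrt u$. It also holds for
$W^*=\pi_zW+(I-\pi_z)W'$ with $\varepsilon=Ce^{-N}$. In the second case,
average over $W'$.
\end{proof}

\section{Transport bounds from a Stein kernel}
\label{app:transport}

The following estimate is due to Ledoux, Nourdin and Peccati \cite{LNP}, and in
its dimension-free form to Fathi \cite{Fathi}. We include the proof because the
dependence on $p$ and on the dimension matters here.

\begin{lemma}
\label{lem:transport}
Let $p\ge2$. Let $\mathbf Y\in L^p$ be a random vector and $\Gamma\in L^p$ a
random matrix such that
\begin{equation}
 \E[\mathbf Y\phi(\mathbf Y)]=\E[\Gamma\,\nabla\phi(\mathbf Y)]
 \label{eq:stein}
\end{equation}
for all smooth compactly supported $\phi$. If $\mathbf Z$ is a standard
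Gaussian vector of the same dimension, then
$\cW_p(\mathbf Y,\mathbf Z)\le\sqrt p\,\bigl\|\|\Gamma-I\|\bigr\|_p$.
\end{lemma}

\begin{proof}
Take $\mathbf Z$ independent of $(\mathbf Y,\Gamma)$, and put
$\mathbf Y_\theta=\cos\theta\,\mathbf Y+\sin\theta\,\mathbf Z$ for
$0\le\theta\le\pi/2$. For $\theta>0$, identity \eqref{eq:stein} and integration
by parts in $\mathbf Z$ give
\[
 \sin\theta\,\E[\mathbf Y\phi(\mathbf Y_\theta)]
 =\cos\theta\,\E[\Gamma\mathbf Z\,\phi(\mathbf Y_\theta)].
\]
The laws of $\mathbf Y_\theta$ therefore solve the continuity equation with
velocity
\[
 \E[\partial_\theta\mathbf Y_\theta\mid\mathbf Y_\theta]
 =\cos\theta\,\E[(I-\Gamma)\mathbf Z\mid\mathbf Y_\theta].
\]
The $\cW_p$ distance between the endpoints of such a curve is at most the time
integral of the $L^p$ norm of its velocity \cite[Theorem~8.3.1]{AGS}. Hence
$\cW_p(\mathbf Y,\mathbf Z)\le\|(I-\Gamma)\mathbf Z\|_p$. Hypercontractivity in
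$\mathbf Z$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Adams} J.~C. Adams, On the expression of the product of any two
Legendre's coefficients by means of a series of Legendre's coefficients,
\emph{Proc. Roy. Soc. London} 27 (1878).

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient Flows in
Metric Spaces and in the Space of Probability Measures}, 2nd ed.,
Birkh\"auser, 2008.

\bibitem{AGLS} M.~Ancona, L.~Gass, T.~Letendre and M.~Stecconi, Zeros and
critical points of Gaussian fields: cumulants asymptotics and limit theorems,
arXiv:2501.10226.

\bibitem{AP} J.~Angst and G.~Poly, On the absolute continuity of random nodal
volumes, \emph{Ann. Probab.} 48 (2020).

\bibitem{Assaad} O.~J. Assaad, Quadratic variations of rough generalized
Hermite processes: hidden long memory and a universal Gaussian boundary field,
arXiv:2609.27789.

\bibitem{AW} J.-M. Aza\"is and M.~Wschebor, \emph{Level Sets and Extrema of
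Random Processes and Fields}, Wiley, 2009.

\bibitem{Barthe} F.~Barthe, On a reverse form of the Brascamp--Lieb inequality,
\emph{Invent. Math.} 134 (1998).

\bibitem{Berry} M.~V. Berry, Statistics of nodal lines and points in chaotic
quantum billiards: perimeter corrections, fluctuations, curvature,
\emph{J. Phys. A} 35 (2002).

\bibitem{Chatterjee} S.~Chatterjee, Fluctuations of eigenvalues and second
order Poincar\'e inequalities, \emph{Probab. Theory Related Fields} 143 (2009).

\bibitem{DF} H.~Donnelly and C.~Fefferman, Nodal sets of eigenfunctions on
Riemannian manifolds, \emph{Invent. Math.} 93 (1988).

\bibitem{Fathi} M.~Fathi, Stein kernels and moment maps, \emph{Ann. Probab.} 47
(2019).

\bibitem{FMN} V.~F\'eray, P.-L. M\'eliot and A.~Nikeghbali, \emph{Mod-$\phi$
Convergence: Normality Zones and Precise Deviations}, Springer, 2016.

\bibitem{GPS} L.~Gass, G.~Peccati and M.~Stecconi, Scars in random waves and
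the FGF 1/2 universality class, arXiv:2606.07842.

\bibitem{Grotto} F.~Grotto, The missing central limit theorems for local
functionals of Berry's random wave model, arXiv:2606.06489.

\bibitem{JN} A.~Jaramillo and D.~Nualart, Functional limit theorem for the
self-intersection local time of the fractional Brownian motion,
arXiv:1701.05289.

\bibitem{LNP} M.~Ledoux, I.~Nourdin and G.~Peccati, Stein's method, logarithmic
Sobolev and transport inequalities, \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{MRT} C.~Macci, M.~Rossi and A.~P. Todino, Moderate deviation estimates
for nodal lengths of random spherical harmonics, \emph{ALEA} 18 (2021);
numbering as in arXiv:2006.05290.

\bibitem{MPRW} D.~Marinucci, G.~Peccati, M.~Rossi and I.~Wigman,
Non-universality of nodal length distribution for arithmetic random waves,
\emph{Geom. Funct. Anal.} 26 (2016).

\bibitem{MRW} D.~Marinucci, M.~Rossi and I.~Wigman, The asymptotic equivalence
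of the sample trispectrum and the nodal length for random spherical harmonics,
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).

\bibitem{MW} D.~Marinucci and I.~Wigman, On nonlinear functionals of random
spherical eigenfunctions, \emph{Comm. Math. Phys.} 327 (2014).

\bibitem{NEM} P.~Nevai, T.~Erd\'elyi and A.~P. Magnus, Generalized Jacobi
weights, Christoffel functions, and Jacobi polynomials, \emph{SIAM J. Math.
Anal.} 25 (1994).

\bibitem{NN} I.~Nourdin and D.~Nualart, The functional Breuer--Major theorem,
\emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{NP} I.~Nourdin and G.~Peccati, \emph{Normal Approximations with
Malliavin Calculus}, Cambridge University Press, 2012.

\bibitem{NPR} I.~Nourdin, G.~Peccati and G.~Reinert, Second order Poincar\'e
inequalities and CLTs on Wiener space, \emph{J. Funct. Anal.} 257 (2009).

\bibitem{Pisier} G.~Pisier, Probabilistic methods in the geometry of Banach
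spaces, in \emph{Probability and Analysis}, Lecture Notes in Math. 1206,
Springer, 1986.

\bibitem{ST} M.~Stecconi and A.~P. Todino, Statistics on Yau's conjecture:
variance asymptotics, arXiv:2607.09946.

\bibitem{Taqqu} M.~S. Taqqu, Law of the iterated logarithm for sums of
non-linear functions of Gaussian variables that exhibit a long range
dependence, \emph{Z. Wahrsch. Verw. Gebiete} 40 (1977).

\bibitem{Wigman} I.~Wigman, Fluctuations of the nodal length of random
spherical harmonics, \emph{Comm. Math. Phys.} 298 (2010).

\bibitem{WigmanSurvey} I.~Wigman, On the nodal structures of random fields: a
decade of results, arXiv:2206.10020.

\end{thebibliography}
\end{document}
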